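\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\Or}{\mathcal O}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\div}{\operatorname{div}}

\title{Electrokinetic Instability in Nernst-Planck-Navier-Stokes Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A binary electrolyte conducting a current toward an ion-selective wall is observed to start moving when the voltage is large. We prove that this electrokinetic instability occurs in the full Nernst-Planck-Navier-Stokes system. At small Debye length the quiescent conducting state is linearly and nonlinearly unstable, already at voltages logarithmic in the Debye length. The instability criterion and the growth rates are asymptotically those of the formal slip model of Rubinstein and Zaltzman. The diffusivities, the viscosity and the horizontal period are arbitrary. We also prove that steady states with constant Dirichlet data are not unique, and that the number of steady convective states can be arbitrarily large.
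\end{abstract}
\maketitle

\section{Introduction}
The concentrations $c_1,c_2$ of cations and anions in an incompressible fluid, with valences $z_1=1$, $z_2=-1$ and diffusivities $D_i>0$, obey the Nernst-Planck equations
\be
\pa_tc_i+u\cdot\na c_i=D_i\div(\na c_i+z_ic_i\na\Phi).\label{np}
\ee
The potential $\Phi$ solves
\be
-\ep\Delta\Phi=c_1-c_2=\rho,\label{poi}
\ee
where $\sqrt\ep$ is proportional to the Debye length, and the velocity solves
\be
\pa_tu+u\cdot\na u-\nu\Delta u+\na\pi=-K\rho\na\Phi,\qquad\div u=0,\label{nse}
\ee
with $\nu,K>0$. Everything below also holds for Stokes coupling, in which $u\cdot\na u$ is omitted.

The fluid fills the channel $0<y<1$, and all functions are $L$-periodic in the horizontal variables $x=(x_1,x_2)$. The top is a reservoir and the bottom is a cation-selective wall:
\be
c_1=c_2=1,\ \ \Phi=0,\ \ u=0\ \text{ at }y=1;\qquad c_1=N,\ \ \Phi=-V,\ \ u=0\ \text{ at }y=0.\label{bc}
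\ee
Here $N\ge1$ is fixed and $V$ is the applied voltage. For the anions we impose either the Dirichlet condition
\be
c_2=e^{-V}\quad\text{at }y=0,\label{dir}
\ee
which places the problem in the class studied in \cite{cil}, or the blocking condition of an ideal membrane,
\be
\pa_yc_2-c_2\pa_y\Phi=0\quad\text{at }y=0.\label{blo}
\ee
A \emph{quiescent state} is a steady solution with $c_i>0$ and $u=0$ which depends only on $y$. The question is whether it loses stability as $V$ grows.

Rubinstein and Shtilman \cite{rs} found that an extended layer of space charge forms at the wall when the current saturates. Rubinstein and Zaltzman \cite{rz,rz2,zr} replaced this layer, through formal matched asymptotics, by a slip condition for the fluid, and showed that the resulting model is unstable. The instability has since been seen in experiments \cite{exp} and in simulations of (\ref{np})--(\ref{nse}) \cite{dns,dam}. It is a leading explanation of overlimiting currents through membranes.

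The rigorous theory has dealt with regularity and stability. Constantin and Ignatova \cite{ci} proved convergence to Boltzmann states in two dimensions for equilibrium boundary conditions. Motivated by the instability, Constantin, Ignatova and Lee \cite{cil} proved global regularity in three dimensions for arbitrary Dirichlet data and Stokes coupling. In \cite{cil2} they constructed steady states, showed that suitable nonconstant boundary data force a flow, and proved that one dimensional states with weak currents are globally stable. They noted that uniqueness of steady states is not known in general. Lee obtained a finite dimensional global attractor \cite{lee} and the stability of weak flows \cite{lee2}. Stability of Couette states is proved in \cite{pw}. We know of no earlier proof of the electrokinetic instability for the full system, or of steady convection under constant boundary data.

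In this paper we prove both. Let
\be
\kappa=K\ep,\qquad D=\frac{2D_1D_2}{D_1+D_2},\qquad V_*=V-\frac23\log\frac1\ep .\label{par}
\ee
The P\'eclet number $\kappa/(\nu D)$ is a material constant, so the physical limit is $\ep\to0$ with $\kappa$ fixed. The voltage $V_*$ turns out to be, to leading order, the drop across the extended space charge. We assume throughout that
\be
\frac23\log\frac1\ep+\Big(\log\frac1\ep\Big)^{3/4}\le V\le\ep^{-\gamma},\label{range}
\ee
where $\gamma>0$ is a small absolute constant. We show that, for any $\theta>0$, bounded $\kappa$ and small $\ep$, the quiescent state is linearly and nonlinearly unstable if
\be
\frac{\kappa V_*^2}{\nu D}\ge32+\theta\label{crit}
\ee
(Theorems \ref{lin} and \ref{nonlin}). This is the criterion of Rubinstein and Zaltzman. For fixed $\kappa$ it holds in the whole range (\ref{range}). We also find steady solutions with $u\not\equiv0$ which coexist with the quiescent state (Theorem \ref{steady}).

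Multiplying $c_i$ by $t$ changes $(\ep,K)$ into $(t\ep,K/t)$ and preserves $\kappa$. Thus, for \emph{every} choice of $D_1,D_2,\nu,K,\ep$ and $L$, there are positive Dirichlet data, constant on each wall, for which the quiescent state is unstable. Some restriction on the data in the stability results of \cite{cil2,lee2} is therefore unavoidable. We do not prove stability when (\ref{crit}) fails, and we do not estimate the current carried by the convective states. The regularity problem for many species left open in \cite{cil} is not addressed.

Section \ref{prel} describes the quiescent state and the linearized equations. The main step is in Section \ref{ions}. We write the equation for the perturbation of the potential in a nonlocal form which has a maximum principle, and use as barrier the function $y\Phi'(y)$, which comes from the scaling symmetry of (\ref{np}), (\ref{poi}). This treats all the nested boundary layers at once, with no expansion. In Section \ref{slip} we deduce that the feedback on the fluid is close to an operator of rank one, which is the slip law. Section \ref{inst} contains the instability theorems and Section \ref{conv} the construction of convective steady states.

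\section{Preliminaries}\label{prel}
Constants $C,c>0$ depend only on $D_1,D_2,\nu,N$ unless stated otherwise, and $f\asymp g$ means $cg\le f\le Cg$. The letter $b$ stands for absolute exponents, independent of $\gamma$. The number $\gamma$ is fixed by finitely many absolute smallness requirements. We always take $\ep$ small, and $o(1)$ refers to $\ep\to0$, uniformly in the stated ranges. The norm in $L^r$ is $\|\cdot\|_r$. We set
\[
d=\ep^{1/3},\qquad h=\ep^{1/4},\qquad\tau=\ep^{1/16},
\]
and note that (\ref{range}) gives $V+\log\frac1\ep\le CV_*^{4/3}$.

For a quiescent state we write $p=c_1$, $n=c_2$, $\sigma=p+n$ and $E=\Phi'$, so that $\rho=p-n=-\ep E'$. The anion flux $e^{\Phi}(ne^{-\Phi})'$ is constant, and it vanishes under either (\ref{dir}) or (\ref{blo}). The two problems thus have the same quiescent states, and
\be
n=e^\Phi,\qquad p'+pE=J,\qquad pn=Ne^{-V}+J\int_0^yn.\label{base}
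\ee
The constant $J$ is positive, because $J\int_0^1n=1-Ne^{-V}$. It follows that
\be
\sigma'=J-\rho E,\qquad\ep E''=-\rho'=\sigma E-J.\label{sr}
\ee
The first of these has the classical first integral
\be
\sigma-\frac\ep2E^2=2n-\ep E'-\frac\ep2E^2=J(y-\delta),\label{first}
\ee
which defines the constant $\delta$.

\begin{prop}\label{uniq}
There is exactly one quiescent state. It has $E>0$ and $E'\le0$.
\end{prop}
\begin{proof}
Existence is part of Lemma \ref{degree} below, whose proof is independent of what precedes it (see also \cite{cil2}). Since $E'(0)<0=E'(1)$, at a minimum point of $E$ we have $E'=0$ and $E''\ge0$. There $\sigma E\ge J$, so $E>0$. From (\ref{sr}), $-\rho''+(E^2+\sigma/\ep)\rho=JE>0$, and $\rho\ge0$ at the endpoints. Hence $\rho\ge0$.

Take two states with $J_1\ge J_2$ and let $\phi=\Phi_1-\Phi_2$. Subtracting the identities (\ref{first}) gives
\[
-\ep\phi''-\ep\tilde E\phi'+2\tilde n\phi=Q,\qquad\phi(0)=\phi(1)=0,\qquad Q(0)=-\ep\tilde E(0)\phi'(0),
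\]
with $\tilde E,\tilde n>0$ and $Q$ affine and nondecreasing. Suppose $Q\not\equiv0$. If $Q$ had one sign, Hopf's lemma would give $\phi'(0)$ that strict sign, contradicting the formula for $Q(0)$. So $Q$ vanishes at some $y_0\in(0,1)$, $Q(0)<0$ and $\phi'(0)>0$. If $\phi(y_1)\le0$ for some $y_1\in(0,y_0]$, the maximum principle would give $\phi\le0$ on $[0,y_1]$, which is impossible. Thus $\phi>0$ on $(0,y_0]$, and then on $(0,1)$. This contradicts $J_1\int_0^1n_1=J_2\int_0^1n_2$. Therefore $Q\equiv0$ and $\phi\equiv0$.
\end{proof}

\begin{prop}\label{layer}
The quiescent state obeys
\begin{gather}
|J-2|+|n-y|\le CdV,\quad c\sqrt\ep\le\sigma\le C,\quad E\le C\ep^{-1/2},\quad yE\le V\quad\text{on }[0,1],\label{all}\\
|p-y|\le CdV,\qquad yE\le C\quad\text{on }[h,1],\label{bulk}\\
M:=\int_0^1yE^2dy=\frac38V_*^2(1+o(1)).\label{M}
\end{gather}
\end{prop}
\begin{proof}
Because $E$ decreases and $\int_0^1E=V$, we have $yE\le V$. Evaluating (\ref{first}) at $1$ gives $J(1-\delta)=2-\frac\ep2E(1)^2\in[1,2]$. Since $\sigma>0$,
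\[
E\ge E_0:=\big(2J(\delta-y)_+/\ep\big)^{1/2},\qquad A:=\int_0^1E_0=\tfrac23(2J/\ep)^{1/2}\delta_+^{3/2}\le V.
\]
If $\delta>0$ then $J\ge1$. In all cases, then, $\delta_+\le CdA^{2/3}$ and $J\le3$. Evaluating (\ref{first}) at $0$ gives
\be
\frac\ep2E(0)^2=N+e^{-V}+J\delta\le C,\label{E0}
\ee
so $E\le C\ep^{-1/2}$ and $\sigma\le C$.

Let $f=2n-J(y-\delta)_+$. Then $f\le2n$ and, by (\ref{first}), $f\le\frac\ep2E^2$. Where $f\ge2d$ we get $f'\ge2nE-3\ge f(2f/\ep)^{1/2}-3\ge1$. As $f(1)\le\ep V^2<2d$, it follows that
\be
2n\le J(y-\delta)_++2d\quad\text{on }[0,1].\label{nup}
\ee
Now (\ref{first}) yields $E'\le\frac12(\Theta^2-E^2)$ with $\Theta=(E_0^2+4d^{-2})^{1/2}$. We have $|\Theta'|\le J/(\ep\Theta)\le\Theta/d$. With $l=2/E(0)\ge c\sqrt\ep$, the function $\Theta+1/d+2/(y+l)$ is a supersolution of this Riccati inequality, and so
\be
0\le E-E_0\le\frac3d+\frac2{y+l}.\label{Eup}
\ee
In particular $E\le5/d$ for $y\ge\delta_++d$. Averaging (\ref{first}) over $[y-d,y]$, and using that $n$ increases, we obtain
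\be
2n\ge J(y-\delta)-8d\quad\text{for }y\ge\delta_++2d.\label{nlow}
\ee

Let $y_1=\delta_++10d$. Then $J(y_1-\delta)\ge10d$. For $\delta>0$ this follows from $J\ge1$, and for $\delta\le0$ from $J(y-\delta)\ge yJ(1-\delta)$. Hence $n(y_1)\ge d$, and
\[
V=\int_0^{y_1}E-\log n(y_1)\le A+\frac{3y_1}d+2\log\Big(1+\frac{y_1}l\Big)+\log\frac1d\le A+C(1+A^{2/3})+\frac23\log\frac1\ep.
\]
Since $V_*\to\infty$, we conclude that $A\to\infty$, $\delta>0$ and $\delta\asymp dA^{2/3}$. By (\ref{E0}), $l\asymp\sqrt\ep$. On $[0,\delta]$ we have $E'\ge-\frac12E^2$, so $E\ge2/(y+l)$ there. Also $n(\delta)\le d$ by (\ref{nup}). Therefore
\[
V\ge\int_0^d\frac{2\,dy}{y+l}+\int_d^\delta E_0+\log\frac1d\ge A-C(1+A^{1/3})+\frac23\log\frac1\ep.
\]
Thus $A=V_*(1+o(1))$.

We now have $|J-2|\le C\delta$ and, by (\ref{nup}), (\ref{nlow}), $|n-y|\le C\delta$. For $y\ge C\delta$, with $C$ large, this gives $yE(y)\le2\log(n(y)/n(y/2))\le C$. The bound on $p$ follows from (\ref{first}). The lower bound on $\sigma$ follows from $\sigma'\ge J-E(0)\sigma$ and $\sigma(0)\ge1$. Finally $\int_0^1yE_0^2=\frac38A^2$. Using (\ref{Eup}) for $y\le C\delta$ and $yE\le C$ beyond,
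\[
\int_0^1y(E-E_0)^2dy\le C(\delta/d)^2+C\log\frac1\ep\le CV_*^{4/3}.
\]
This proves (\ref{M}).
\end{proof}

We linearize at the quiescent state. Let $(P,R,\phi,v)(y)e^{\lambda t+i\xi\cdot x}$ be the perturbations of $c_1,c_2,\Phi$ and of the vertical velocity. Put $k=|\xi|$, $\Delta_k=\pa_y^2-k^2$, and
\[
\eta=R/n-\phi,\qquad j_1=P'+EP+p\phi',\qquad j_2=R'-ER-n\phi'=n\eta'.
\]
The linearization of (\ref{np}), (\ref{poi}) is
\begin{align}
j_1'&=k^2(P+p\phi)+(\lambda P+vp')/D_1,\label{l1}\\
j_2'&=k^2n\eta+(\lambda R+vn')/D_2,\label{l2}\\
-\ep\Delta_k\phi&=P-R,\label{l3}
\end{align}
with
\be
P=\phi=0\ \text{ at }y=0,1,\qquad\eta(1)=0,\qquad\text{and either }\ \eta(0)=0\ \text{ or }\ j_2(0)=0,\label{l4}
\ee
according to whether (\ref{dir}) or (\ref{blo}) is imposed. Up to a gradient, the linearized force is vertical and equals $-K((P-R)E-\rho'\phi)=\kappa(E\Delta_k\phi-E''\phi)$. Eliminating the pressure, we get
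\be
\mathcal Sv:=(\nu\Delta_k-\lambda)\Delta_kv=\kappa k^2(E\Delta_k\phi-E''\phi),\qquad v=v'=0\ \text{ at }y=0,1.\label{l5}
\ee
We call these boundary conditions clamped. For $k>0$, a nonzero solution of (\ref{l1})--(\ref{l5}) gives an eigenfunction of the linearized system, with horizontal velocity $i\xi v'/k^2$. We only need real $\lambda\ge0$, and we set
\[
m=1+k,\qquad q=(m^2+\lambda)^{1/2},\qquad\beta=(k^2+\lambda/D)^{1/2},\qquad\chi(y)=\frac{\sinh\beta(1-y)}{\sinh\beta},
\]
with $\chi=1-y$ if $\beta=0$.

\section{Ionic response}\label{ions}
Here $v$ is given. It belongs to $Y=H_0^1(0,1)$, with the norm $\|v\|_Y=\|v\|_\infty+\tau\|v'\|_2$.

\begin{prop}\label{resp}
Let $k,\lambda\ge0$ and $q\le\ep^{-3\gamma}$. For each $v\in Y$ the problem (\ref{l1})--(\ref{l4}) has a unique solution, and
\be
\|\phi-a\,yE\|_\infty\le C(mq)^{-1/2}\|v\|_Y,\qquad\text{where}\quad a=-\frac1{3D}\int_0^1\chi v\,dy.\label{key}
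\ee
\end{prop}
\begin{proof}
For a solution, let $X=\|\phi\|_\infty+\|\eta\|_\infty+\|j_1\|_\infty+\|v\|_Y$. In this proof $f=\Or(\alpha)$ means $|f|\le C\ep^{-b\gamma}\alpha X$, so that powers of $q$, $V$ and $\log\frac1\ep$ are absorbed. We write $f\simeq g$ if $\int_0^y(f-g)=\Or(\tau)$ for all $y$.

\smallskip
\emph{Step 1. The total concentration.} By (\ref{base}), $(n(P+p\phi))'=n(j_1+J\phi)$, and so
\be
P+p\phi=\frac1n\int_0^yn(j_1+J\phi).\label{Pint}
\ee
As $n$ increases, $P=\Or(1)$. Also $R=n(\eta+\phi)=n\,\Or(1)$. By (\ref{l3}), $\ep\phi''=\Or(1)$, and by interpolation $\phi'=\Or(\ep^{-1/2})$. The linearization of the quantity in (\ref{first}) is
\[
Q=P+R-\ep E\phi'=\Or(1),\qquad\text{and}\qquad Q'=j_1+j_2-\ep k^2E\phi .
\]
We have $\int_0^1\rho\le\ep E(0)\le C\sqrt\ep$ and $\ep E\phi'=(\ep E\phi)'+\rho\phi$. Together with (\ref{l3}), these give
\be
\int_0^y\rho\phi,\quad\int_0^y(2P-Q),\quad\int_0^y(2R-Q)=\Or(\sqrt\ep).\label{neutral}
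\ee
On $[0,h]$ we have $|v|\le\sqrt h\|v'\|_2\le\tau\|v\|_Y$. By Proposition \ref{layer}, $\|p-y\|_2+\|n-y\|_2\le C\tau^2$. An integration by parts, with (\ref{all}) and (\ref{bulk}), then shows that $vp'\simeq v\simeq vn'$. Adding (\ref{l1}) and (\ref{l2}), we arrive at
\be
Q'(y)=Q'(0)+\int_0^y\Big(\beta^2Q+\frac{2v}D\Big)+\Or(\tau).\label{Qeq}
\ee
Since $Q=\Or(1)$, this implies $Q'=\Or(1)$. By (\ref{neutral}), $\int_0^hQ=2\int_0^hR+\Or(\sqrt\ep)=\Or(h^2)$, and hence $Q(0)=\Or(h)$. Moreover $Q(1)=-\ep E(1)\phi'(1)=\Or(\sqrt\ep)$.

Let $s$ solve $s''-\beta^2s=v/D$ with $s(0)=s(1)=0$. Then
\be
s'(0)=3a,\qquad q^2|s|+q|s'|+|s''|\le C\|v\|_\infty.\label{s}
\ee
We subtract from $Q-2s$ the primitive of the error in (\ref{Qeq}) and apply the maximum principle. This gives
\be
Q=2s+\Or(\tau),\qquad Q'=2s'+\Or(\tau),\qquad R\simeq s.\label{Qs}
\ee

\emph{Step 2. The anions.} Because $n$ increases, (\ref{l2}) gives $j_2(y)=j_2(0)+n(y)\Or(1)$. Hence
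\be
\eta(y)=\eta(0)+j_2(0)\int_0^y\frac1n+\Or(y).\label{eta0}
\ee
In the blocking case $j_2(0)=0$. In the Dirichlet case $\eta(0)=\eta(1)=0$, and
\[
\int_0^1\frac1n\ge\int_0^1e^{V-E(0)y}dy\ge c\sqrt\ep\,e^V\ge c\ep^{-1/6}.
\]
In both cases (\ref{eta0}) shows that $j_2(0)=\Or(\tau)$, and that $|\eta|\le|\eta(h)|+\Or(\tau)$ on $[0,h]$. Integrating (\ref{l2}) and using (\ref{Qs}), we find
\be
j_2=k^2\int_0^yn\eta+\frac1{D_2}\int_0^y(\lambda s+v)+\Or(\tau).\label{j2}
\ee
Let $\tilde\eta(y)=\eta(\max\{y,h\})$ and define $F$ by
\[
y\tilde\eta'=k^2\int_0^yz\tilde\eta\,dz+\frac1{D_2}\int_0^y(\lambda s+v)+F.
\]
On $[0,h)$ we have $F=\Or(y)$. On $(h,1]$ we have $|y/n-1|\le C\ep^{1/12}V$, so (\ref{j2}) gives $F=\Or(\tau)$. Thus $\zeta_1(y)=-\int_y^1F(z)z^{-1}dz=\Or(\tau)$. Since $\lambda s+v=D\Delta_ks$, the function $\zeta=\tilde\eta-\frac D{D_2}\frac sy-\zeta_1$ solves
\[
(y\zeta')'-k^2y\zeta=\frac D{D_2}\Big(\frac sy\Big)'+k^2y\zeta_1,\qquad(y\zeta')(0)=\zeta(1)=0.
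\]
The Green function $H(y,z)\ge0$ of this Bessel problem obeys $k^2\int_0^1H(y,z)z\,dz\le1$ and
\[
H(y,z)\le\min\{\log(1/z),\,I_0(kz)K_0(kz)\}\le C\log\Big(1+\frac1{mz}\Big).
\]
By (\ref{s}), $|s/y|\le Cq^{-1}\|v\|_\infty$ and $|(s/y)'|\le C\min\{1,(qy)^{-1}\}\|v\|_\infty\le C(qy)^{-1/2}\|v\|_\infty$. Therefore
\be
\|\eta\|_\infty\le C(mq)^{-1/2}\|v\|_\infty+\Or(\tau).\label{eta}
\ee
We also have $j_1=2s'-j_2+\Or(\tau)$ and $j_2=\Or(\tau+y)$. With (\ref{all}), (\ref{s}) and (\ref{j2}), these give
\be
j_1=3Ja+\Or(\tau+y),\qquad\|j_1\|_\infty\le Cq^2\|v\|_\infty+\Or(\tau).\label{j1}
\ee

\emph{Step 3. The potential.} Define
\[
\mathcal Af=-\ep f''+\sigma f-\frac Jn\int_0^ynf,\qquad\mathcal Lf=-\ep f''-\ep Ef'+2nf.
\]
Using (\ref{Pint}), or the definition of $Q$, we write (\ref{l3}) in two ways:
\be
\mathcal A\phi=\frac1n\int_0^ynj_1-n\eta-\ep k^2\phi,\qquad\mathcal L\phi=Q-2n\eta-\ep k^2\phi.\label{two}
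\ee
By (\ref{base}), $p=p_0+p_1$ with $p_0=Ne^{-V}/n$ and $p_1=\frac Jn\int_0^yn$. From (\ref{sr}), (\ref{first}) and $n'=nE$ we obtain the exact identities
\be
\mathcal A1=n+p_0,\qquad\mathcal A(yE)=3p_1+2(p_0-n),\qquad\mathcal L(yE)=3Jy-2J\delta-4n.\label{ident}
\ee
By (\ref{j1}) and $\sigma\ge c\sqrt\ep$, there is a number $0\le\omega=\Or(\sqrt\tau)$ such that $|j_1-3Ja|\le J\omega$ on $[0,\sqrt\tau]$ and $\ep k^2|\phi|\le\omega\sigma$ on $[0,1]$. Fix a sign and put
\[
\tilde a=\pm a+\omega,\qquad f=\pm\phi-\tilde a\,yE.
\]
Then $f(0)=0$ and $f(1)\le C|\tilde a|$. Suppose that the maximum of $f$ over $[0,1]$ is positive and is attained at $y_*\in(0,1)$.

If $y_*\le\sqrt\tau$, we use $\mathcal A$. Since $\sigma=p_1+n+p_0$, at $y_*$ we have
\[
(n+p_0)f\le\mathcal Af\le-\omega p_1+\big(\|\eta\|_\infty+\omega+2|\tilde a|\big)(n+p_0).
\]
If $y_*>\sqrt\tau$, we use $\mathcal L$. There $n\asymp\sigma\asymp y$, and by (\ref{s}), (\ref{Qs}), at $y_*$ we have
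\[
2nf\le\mathcal Lf\le Cy\big(q^{-1}\|v\|_\infty+\|\eta\|_\infty+\omega+|\tilde a|\big)+\Or(\tau).
\]
In every case, (\ref{eta}), $|a|\le Cq^{-1}\|v\|_\infty$ and $\omega yE\le\omega V$ lead to
\be
\|\phi-a\,yE\|_\infty\le C(mq)^{-1/2}\|v\|_\infty+\Or(\sqrt\tau).\label{phi}
\ee

From (\ref{eta}), (\ref{j1}) and (\ref{phi}) we get $X\le C(q^2+V)\|v\|_Y+C\ep^{1/32-b\gamma}X$. For small $\gamma$ the last term is absorbed, and the error in (\ref{phi}) is at most $q^{-1}\|v\|_Y$. This proves (\ref{key}) and uniqueness. For a linear two point boundary value problem, uniqueness implies existence.
\end{proof}

\section{Slip}\label{slip}
The flow driven by a unit slip at the wall is the solution $w$ of
\be
\mathcal Sw=0,\qquad w(0)=0,\quad w'(0)=1,\qquad w(1)=w'(1)=0.\label{w}
\ee
Let $g=g_z$ be the Green function of $\mathcal S$ with clamped conditions and pole $z\in(0,1)$. Green's identity gives $w(z)=\nu g_z''(0)$.

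\begin{lemma}\label{stokes}
For all $k>0$ and $\lambda\ge0$, uniformly in $z$,
\begin{gather}
\|g''\|_2+q\|g'\|_2+mq\|g\|_2\le Cm^{-1/2}q^{-1},\qquad\sup_{[0,1/q]}|g'''|\le C(q/m)^{1/2},\label{g}\\
q\|w\|_\infty+\|w'\|_\infty\le C,\qquad\int_0^1\chi\le\frac Cq,\qquad\int_0^1\chi w\asymp q^{-2}.\label{wb}
\end{gather}
\end{lemma}
\begin{proof}
By the Poincar\'e inequality, $g(z)=\int g\mathcal Sg\ge c(\|g''\|_2^2+q^2\|g'\|_2^2+m^2q^2\|g\|_2^2)$. Together with $g(z)^2\le2\|g\|_2\|g'\|_2$, this gives the first bound. The equation then shows that $\nu g''''$ is a Dirac mass plus a function of $L^2$ norm at most $Cqm^{-1/2}$. On $[0,1/q]$, $|g'''|$ is bounded by its variation plus $Cq^{3/2}\|g''\|_2$. This gives the second bound.

Let $\alpha=(k^2+\lambda/\nu)^{1/2}$, and let $w_\infty(y)$ be the average of $ye^{-ty}$ over $t\in[k,\alpha]$. Thus $w_\infty=(e^{-ky}-e^{-\alpha y})/(\alpha-k)$, or $ye^{-ky}$ if $\lambda=0$. It solves $\mathcal Sw_\infty=0$ with the data of $w$ at $0$. The average of a decreasing function over $[k,\alpha]$ is at most its average over $[0,\alpha]$. Hence $0\le w_\infty\le C/q$ on $[0,1]$. Comparing with $Ce^{-t/4}$, we see in the same way that the first three derivatives of $w_\infty$ are bounded by $C/q$ on $[\frac13,1]$. Take a cutoff $\psi$ equal to $1$ on $[0,\frac13]$ and to $0$ near $1$. Then $w-\psi w_\infty$ is clamped and $\|\mathcal S(\psi w_\infty)\|_2\le Cq$, so $|w-\psi w_\infty|(z)\le Cq\|g_z\|_2\le C/q$.

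Thus $\|w\|_\infty\le C/q$. After rescaling $y$ by $q$, the equation for $w$ has bounded coefficients, so $|w'|\le C$ and $|w''|\le Cq$. The characteristic roots of $\mathcal S$ are real. By Rolle's theorem $w$ has at most three zeros counted with multiplicity, and so $w>0$ on $(0,1)$. On $[0,c/q]$ we have $w\ge y/2$ and $\chi\ge\frac12$. The bound on $\int\chi$ follows from $1+\beta\asymp q$, and (\ref{wb}) follows.
\end{proof}

Given $v\in Y$, let $\phi$ be the potential of Proposition \ref{resp}, and let $\mathcal Tv$ be the solution of (\ref{l5}) with this $\phi$ on the right. The operator $\mathcal T$ is compact on $Y$. The number $\lambda$ is an eigenvalue of (\ref{l1})--(\ref{l5}) exactly when $\mathcal Tv=v$ has a nonzero solution.

\begin{prop}\label{rank}
Let $k>0$, $\lambda\ge0$ and $q\le\ep^{-3\gamma}$. Then
\be
\mathcal Tv=\frac{\kappa k^2}\nu\Lambda(v)\,w+Bv,\label{T}
\ee
where the functional $\Lambda$ and the operator $B$ depend continuously on $\lambda$, and
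\be
\Big|\Lambda(v)-\frac M{3D}\int_0^1\chi v\Big|\le\frac{CV}{(mq)^{1/2}}\|v\|_Y,\qquad\|B\|_{Y\to Y}\le\frac{C\kappa k^2}{mq}.\label{LB}
\ee
\end{prop}
\begin{proof}
Let $\|v\|_Y=1$ and $\mu=(mq)^{-1/2}$. For small $\gamma$ we have $hV^2\le1/q$. Define
\[
\Lambda(v)=\int_0^{1/q}\phi\,(2yE'+E)\,dy,
\]
and define $B$ by (\ref{T}). Both are continuous in $\lambda$, because they are given by uniquely solvable boundary value problems. Since $E$ decreases, $\int_0^1(y|E'|+E)\le2V$. Also
\[
\int_0^{1/q}yE(2yE'+E)\,dy=(yE)^2\big|_{y=1/q}-M+\int_{1/q}^1yE^2dy,
\]
which differs from $-M$ by at most $CV$, by (\ref{bulk}). The first bound in (\ref{LB}) now follows from (\ref{key}).

Testing (\ref{l5}) with $g=g_z$, we have
\be
\mathcal Tv(z)=\kappa k^2\int_0^1\phi\,(2E'g'+E\Delta_kg)\,dy.\label{dual}
\ee
By (\ref{key}), $|\phi|\le C\mu(1+yE)$. On $[0,1/q]$, (\ref{g}) and $|g|\le y^{3/2}\|g''\|_2$ give
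\[
|2E'g'+E\Delta_kg-g''(0)(2yE'+E)|\le C(q/m)^{1/2}(y^2|E'|+yE).
\]
Splitting at $y=h$, we see that $\int_0^{1/q}(1+yE)(y^2|E'|+yE)\le C(hV^2+1/q)\le C/q$. This interval therefore contributes at most $C\kappa k^2\mu^2$ to $Bv(z)$. On $[1/q,1]$ we have $|\phi|\le C\mu$, $E\le C/y$ and $|g'|\le\sqrt y\|g''\|_2$. Hence
\[
\int_{1/q}^1|2E'g'+E\Delta_kg|\le2\|g''\|_2\int_{1/q}^1\sqrt y\,|E'|+C\sqrt q\,\|\Delta_kg\|_2\le C\mu.
\]
Thus $\|Bv\|_\infty\le C\kappa k^2\mu^2$.

For the derivative a crude bound suffices. Given $f\in L^2$, the clamped solution of $\mathcal Sg=-f'$ obeys $\|g''\|_\infty\le C\|g\|_{H^3}\le Cq^4\|f\|_2$, by the energy estimate and the equation. With this $g$, the right side of (\ref{dual}) equals $\int(\mathcal Tv)'f$. It is at most $C\kappa k^2q^2V^2\|g''\|_\infty$. Using also (\ref{wb}), we obtain $\tau\|(Bv)'\|_2\le C\kappa k^2\tau\ep^{-b\gamma}\le C\kappa k^2\mu^2$.
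\end{proof}

\section{Instability}\label{inst}
Define
\be
\mathcal R(k,\lambda)=\frac{\kappa V_*^2k^2}{8\nu D}\int_0^1\chi w\,dy\ \asymp\ \frac{\kappa V_*^2k^2}{q^2}.\label{R}
\ee
The equation $\mathcal R=1$ is the dispersion relation of the linearized slip model of \cite{rz,rz2}, with fluid inertia retained. In that model $\mathcal Sv=0$ and $v'(0)=-\frac{\kappa}{8\nu}V_*^2k^2s'(0)$, with $s$ as in (\ref{s}). An elementary integration gives
\be
\mathcal R(k,0)=\frac{\kappa V_*^2}{32\nu D}\cdot\frac{\sinh^3k-k^3\cosh k}{\sinh k\,(\sinh^2k-k^2)},\label{curve}
\ee
and the last factor tends to $1$ as $k\to\infty$.

When $\|B\|\le\frac12$ we set
\[
G=\frac{\kappa k^2}\nu\Lambda\big((I-B)^{-1}w\big).
\]
By (\ref{T}), $\mathcal Tv=v$ has a nonzero solution if and only if $G=1$. By (\ref{wb}), $\|w\|_Y\le C/q$, and so $\|(I-B)^{-1}w-w\|_Y\le C\|B\|/q$. From (\ref{M}), (\ref{wb}), (\ref{LB}) and $V\le CV_*^{4/3}$ we deduce
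\be
\Big|\frac G{\mathcal R}-1\Big|\le o(1)+\frac{C\kappa k^2}{mq}+CV_*^{-2/3}\Big(\frac qm\Big)^{1/2}.\label{G}
\ee

\begin{thm}\label{lin}
Let $D_1,D_2,\nu,\kappa_1>0$, $N\ge1$ and $0<\theta<\frac12$ be given. There is $\ep_0>0$ such that the following holds for $\ep<\ep_0$, $0<\kappa\le\kappa_1$ and $V$ in the range (\ref{range}), under either (\ref{dir}) or (\ref{blo}). For every $0<k\le\ep^{-\gamma}$ with $\mathcal R(k,0)\ge1+\theta$, the problem (\ref{l1})--(\ref{l5}) has an eigenvalue $\lambda>0$, with $v\not\equiv0$, such that
\be
|\mathcal R(k,\lambda)-1|\le\theta.\label{disp}
\ee
\end{thm}
\begin{proof}
Here $C$ may depend on $\kappa_1$. The function $\mathcal R(k,\cdot)$ is continuous and tends to zero. So there are $0\le\lambda_1<\lambda_2$ with $\mathcal R(k,\lambda_1)=1+\theta$ and $\mathcal R(k,\lambda_2)=1-\theta$, such that (\ref{disp}) holds between them. On $[\lambda_1,\lambda_2]$, (\ref{R}) gives $q\asymp\sqrt\kappa\,V_*k$. Hence $q\le\ep^{-3\gamma}$, $\kappa k^2/(mq)\le C/V_*$ and $q/m\le CV_*$. Proposition \ref{rank} applies, $\|B\|=o(1)$, and the right side of (\ref{G}) is $o(1)$. For small $\ep$, the continuous function $G$ is larger than $1$ at $\lambda_1$ and smaller than $1$ at $\lambda_2$. It equals $1$ in between.
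\end{proof}

\begin{rem}
For fixed $\kappa$ and $L$, all wave numbers $2\pi/L\le k\le\ep^{-\gamma}$ are unstable, with $\lambda\asymp\kappa V_*^2k^2$. If instead $\kappa V_*^2$ stays bounded, then (\ref{G}) shows that $\lambda=0$ is an eigenvalue with $0<k\le\ep^{-\gamma}$ only if $\mathcal R(k,0)=1+o(1)$. Thus (\ref{curve}) gives the limiting curve of stationary neutral modes of the full system in this band.
\end{rem}

\begin{thm}\label{nonlin}
Let $D_1,D_2,\nu,\kappa_1,L,\theta>0$ and $N\ge1$ be given. Let $\ep$ be small enough, let $\kappa\le\kappa_1$, and assume (\ref{range}) and (\ref{crit}). Under either (\ref{dir}) or (\ref{blo}), the quiescent state of (\ref{np})--(\ref{bc}) has an unstable manifold of dimension at least $\ep^{-\gamma}$. In particular there is $r>0$, depending on the parameters, such that every $H^1$ neighborhood of the quiescent state contains the initial datum of a strong solution with $c_i>0$ and $\|u(t)\|_2\ge r$ at some later time.
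\end{thm}
\begin{proof}
By (\ref{crit}), (\ref{curve}) and Theorem \ref{lin}, there is $k_0=k_0(\theta)$ such that each $\xi\in\frac{2\pi}L\mathbb Z^2$ with $k_0\le|\xi|\le\ep^{-\gamma}$ carries a positive eigenvalue. For small $\ep$ this gives more than $\ep^{-\gamma}$ independent real eigenfunctions, each with nonzero velocity.

Under (\ref{dir}), the perturbation $U$ of $(c_1,c_2,u)$ solves $\pa_tU=\mathcal GU+\mathcal N(U)$ in $L^2$. The operator $\mathcal G$ is a lower order perturbation of the Laplace and Stokes operators, so it has compact resolvent and generates an analytic semigroup. The map $\mathcal N$ is smooth from the fractional power space $\mathcal X\subset H^{7/4}\subset L^\infty$ of exponent $\frac78$ into $L^2$, and vanishes to second order at $0$.

Under (\ref{blo}), the same holds near $U=0$ if $c_2$ is replaced by $\tilde c_2=c_2e^{-\Phi}$, which obeys a Neumann condition at $y=0$. Indeed, $-\ep\Delta\Phi+\tilde c_2e^\Phi=c_1$ determines $\Phi$ smoothly, and
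\[
\pa_t\tilde c_2=D_2\Delta\tilde c_2+(D_2\na\Phi-u)\cdot\na\tilde c_2-\tilde c_2(\Psi+u\cdot\na\Phi).
\]
Here $\Psi\in H^1_0$ is defined by $-\ep\Delta\Psi=\div\big(\sum_iz_iD_i(\na c_i+z_ic_i\na\Phi)-\rho u\big)$, and is of lower order. Solutions of this system solve the original one, because they obey $(-\ep\Delta+c_2)(\pa_t\Phi-\Psi)=0$.

We use the standard Lyapunov-Perron construction \cite[Chapter 5]{henry}. Choose $\omega>0$ below the eigenvalues found above, with no spectrum on $\operatorname{Re}\lambda=\omega$. Let $\Pi$ be the spectral projection for $\operatorname{Re}\lambda>\omega$. For small $U_+$ in the range of $\Pi$, the equation
\[
U(t)=e^{t\mathcal G}U_++\int_0^te^{(t-t')\mathcal G}\Pi\mathcal N(U)\,dt'+\int_{-\infty}^te^{(t-t')\mathcal G}(I-\Pi)\mathcal N(U)\,dt'
\]
is solved by contraction in the norm $\sup_{t\le0}e^{-\omega t}\|U(t)\|_{\mathcal X}$. The values $U(0)=U_++O(\|U_+\|^2)$ form the manifold. Take for $U_+$ a small multiple of one of the eigenfunctions. Then $c_i>0$ and $r=\|u(0)\|_2>0$, while $U(t)\to0$ in $H^1$ as $t\to-\infty$.
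\end{proof}

\begin{rem}
The manifold consists of orbits which are bounded backward in time. Any global attractor of the problem contains it, and so has dimension at least $\ep^{-\gamma}$. For finite dimensionality of the attractor see \cite{lee}.
\end{rem}

\section{Convective steady states}\label{conv}
We impose (\ref{dir}), and fix $\kappa>0$ and a compact interval $\mathcal I\subset(0,\infty)$ of periods $L$. The smallness of $\ep$ may now depend on $\kappa$ and $\mathcal I$. We look for steady solutions which depend on $(x_1,y)$ and have no velocity in the $x_2$ direction. We compare a total degree with the index of the basic state, a method introduced for the Taylor and B\'enard problems by Velte and Yudovich.

We use the following facts about the Leray-Schauder degree \cite{deim}. If $\mathcal K$ is linear and compact and $I-\mathcal K$ is invertible, the index of $I-\mathcal K$ is $-1$ raised to the total algebraic multiplicity of the real eigenvalues of $\mathcal K$ larger than $1$. This index is multiplicative and invariant under homotopy. The index of a nondegenerate fixed point is that of its linearization.

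Let $Z_j$ be the space of $C^1$ triples $U=(c_1,c_2,u)$ of period $L/j$ in $x_1$, with the horizontal velocity odd in $x_1$ and the other components even. Let $Z_\infty$ consist of the functions of $y$ alone with $u=0$. For $0\le t\le1$, define $\mathcal F_t(U)=(\hat c_1,\hat c_2,\hat u)$ by solving (\ref{poi}) and
\[
D_i\Delta\hat c_i=t\big(u\cdot\na c_i-D_iz_i\div(c_i\na\Phi)\big),\qquad\nu\Delta\hat u-\na\pi=t(u\cdot\na u+K\rho\na\Phi),\quad\div\hat u=0,
\]
with the boundary conditions (\ref{bc}), (\ref{dir}). This is a smooth compact map of each $Z_j$, $1\le j\le\infty$, into itself. The fixed points of $\mathcal F_1$ are smooth steady states.

\begin{lemma}\label{degree}
Fixed points of $\mathcal F_t$ with $c_i\ge0$ obey $0<c_i\le N$ and $\|U\|_{C^1}\le\ep^{-b}$. In each $Z_j$, $1\le j\le\infty$, the degree of $I-\mathcal F_1$ on $\{\min c_i>0,\ \|U\|_{C^1}<2\ep^{-b}\}$ is $1$. In particular a quiescent state exists.
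\end{lemma}
\begin{proof}
The upper bound is the two species maximum principle used in \cite{cil2}. A fixed point solves
\[
-\Delta c_i+t(u/D_i-z_i\na\Phi)\cdot\na c_i=-tz_ic_i\rho/\ep,
\]
so $c_i>0$ by the strong maximum principle. Suppose that $N_1=\max_i\sup c_i>N$ is attained by $c_i$. The right side is at most $tc_i(N_1-c_i)/\ep$. The strong maximum principle, applied to $N_1-c_i$, gives $c_i\equiv N_1$, which is false on the boundary. Thus $c_i\le N$ and $\|\na\Phi\|_\infty\le\ep^{-b}$.

The energy identity bounds $u$ in $H^1$. The Stokes estimates in two dimensions then bound it in $W^{2,3/2}$ and in $W^{2,6}$. Elliptic estimates and interpolation bound $c_i$ in $W^{2,4}$. All these bounds are powers of $1/\ep$. So no fixed point lies on the boundary of the set, and $\mathcal F_0$ is constant with value inside it.
\end{proof}

\begin{lemma}\label{rigid}
A positive steady state in $Z_1$ with $u\equiv0$ is the quiescent state. Every other positive steady state in $Z_1$ has a least period in $x_1$, which is at least $\ep^b$. The set $\Sigma$ of $k>0$ for which $\lambda=0$ is an eigenvalue of (\ref{l1})--(\ref{l5}) is finite.
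\end{lemma}
\begin{proof}
If $u\equiv0$, then $c_2=e^\Phi$, by the maximum principle for $c_2e^{-\Phi}$. By (\ref{nse}), $\na c_1+c_1\na\Phi=\na(c_1+c_2-\pi/K)$. This field is curl free and divergence free, and its horizontal component vanishes on the walls. So it is a constant vertical vector $Je_y$, and $\na(c_1e^\Phi)=Je^\Phi e_y$. The boundary values force $J\ne0$. Hence $c_1e^\Phi$, and then $\Phi$, depend only on $y$.

The linearization at a positive steady state has coefficients bounded by $\ep^{-b}$, by Lemma \ref{degree}. The energy estimate shows that its steady solutions $\tilde U$ obey $\|\na\tilde U\|_2\le\ep^{-b}\|\tilde U\|_2$. By the Poincar\'e inequality in $x_1$, there is a $b$ such that $\tilde U=0$ whenever $\tilde U$ has zero horizontal mean and period less than $\ep^b$. A steady state in $Z_1$ which is independent of $x_1$ has $u\equiv0$, so the choice $\tilde U=\pa_{x_1}U$ proves the second claim. The same estimate at the quiescent state shows that $\Sigma$ is bounded. It is the set of positive zeros of an entire function of $k$, the determinant of the boundary value problem, so it is finite.
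\end{proof}

\begin{thm}\label{steady}
There is $\kappa_0>0$, depending only on $D_1,D_2,\nu,N$, with the following property. Fix $\kappa>0$ and $\mathcal I$, let $\ep$ be small enough, and assume (\ref{range}). For all but finitely many $L\in\mathcal I$:
\begin{itemize}
\item[(i)] If $L\ge2\pi(\kappa/\kappa_0)^{1/2}$, then (\ref{np})--(\ref{dir}) has, besides the quiescent state, a smooth steady solution with $c_i>0$ and $u\not\equiv0$.
\item[(ii)] If $\kappa\le\kappa_0$, it has at least $\ep^{-\gamma/2}$ such solutions, with pairwise different least periods.
\end{itemize}
\end{thm}
\begin{proof}
Let $k_j=2\pi j/L$. We exclude the finitely many $L\in\mathcal I$ for which some $k_j$ lies in $\Sigma$. The derivative of $\mathcal F_1$ at the quiescent state preserves horizontal Fourier modes. On the mode $k>0$ it acts on $((P,R),v)$ by a block operator
\[
\mathcal K(k)=\begin{pmatrix}\mathcal K_{11}&\mathcal K_{12}\\ \mathcal K_{21}&0\end{pmatrix}.
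\]
On the mode $k=0$ only $\mathcal K_{11}$ is present. Let $\iota(k)$ be the index of $I-\mathcal K(k)$.

Proposition \ref{resp} with $\lambda=0$ and $v=0$ shows that $I-\mathcal K_{11}$ is invertible for $0\le k\le\ep^{-\gamma}$. At $k=0$ its index is $1$, by Lemma \ref{degree} in $Z_\infty$ and Proposition \ref{uniq}. By homotopy in $k$, its index is $1$ on the whole interval. Since $\mathcal K_{21}(I-\mathcal K_{11})^{-1}\mathcal K_{12}=\mathcal T$ at $\lambda=0$, block elimination shows that $\iota(k)$ is the index of $I-\mathcal T$. If $\|B\|\le\frac12$, then $I-B$ has index $1$, and (\ref{T}) gives $\iota(k)=\operatorname{sign}(1-G)$.

At $\lambda=0$ we have $q=m$. By (\ref{LB}) and (\ref{G}), we can choose $\kappa_0$ so that $\kappa k^2/m^2\le\kappa_0$ implies $\|B\|\le\frac12$ and $G\ge\frac12\mathcal R(k,0)$. Moreover $\mathcal R(k,0)\to\infty$ uniformly for $k\ge k_1$. Hence
\be
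\iota(k_j)=-1\quad\text{whenever}\quad k_j\le\ep^{-\gamma}\ \text{ and }\ \kappa\min\{1,k_j^2\}\le\kappa_0.\label{index}
\ee

Fix such a $j$. By compactness, only finitely many $\iota(k_l)$ equal $-1$. Let $j'$ be the largest multiple of $j$ with $\iota(k_{j'})=-1$. The quiescent state is nondegenerate in $Z_{j'}$, with index $\iota(0)\prod_{l\ge1}\iota(k_{lj'})=-1$. The total degree is $1$, so $Z_{j'}\subset Z_j$ contains another positive steady state. By Lemma \ref{rigid} it has $u\not\equiv0$. The choice $j=1$ proves (i).

If $\kappa\le\kappa_0$, we apply this to every prime $j\le L\ep^{-\gamma}/(2\pi)$. The solution found has least period $L/j_*$, where $j$ divides $j_*$, and $j_*\le L\ep^{-b}$ by Lemma \ref{rigid}. Each $j_*$ has at most $\log_2j_*$ prime divisors. By Chebyshev's bound on the number of primes, the number of different values of $j_*$ is at least a constant multiple of $\ep^{-\gamma}(\log\frac1\ep)^{-2}$. This exceeds $\ep^{-\gamma/2}$ and proves (ii).
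\end{proof}

\begin{thebibliography}{99}
\bibitem{ci} P. Constantin, M. Ignatova, On the Nernst-Planck-Navier-Stokes system, Arch. Ration. Mech. Anal. 232 (2019).
\bibitem{cil} P. Constantin, M. Ignatova, F.-N. Lee, Nernst-Planck-Navier-Stokes systems far from equilibrium, Arch. Ration. Mech. Anal. 240 (2021); arXiv:2008.10462.
\bibitem{cil2} P. Constantin, M. Ignatova, F.-N. Lee, Existence and stability of nonequilibrium steady states of Nernst-Planck-Navier-Stokes systems, Physica D 442 (2022); arXiv:2205.11553.
\bibitem{deim} K. Deimling, Nonlinear Functional Analysis, Springer, 1985.
\bibitem{dns} E. A. Demekhin, N. V. Nikitin, V. S. Shelistov, Direct numerical simulation of electrokinetic instability and transition to chaotic motion, Phys. Fluids 25 (2013); arXiv:1306.4259.
\bibitem{dam} C. L. Druzgalski, M. B. Andersen, A. Mani, Direct numerical simulation of electroconvective instability and hydrodynamic chaos near an ion-selective surface, Phys. Fluids 25 (2013).
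\bibitem{henry} D. Henry, Geometric Theory of Semilinear Parabolic Equations, Lecture Notes in Math. 840, Springer, 1981.
\bibitem{lee} F.-N. Lee, Long time dynamics of nonequilibrium electroconvection, arXiv:2301.02088.
\bibitem{lee2} F.-N. Lee, Stability of weak electrokinetic flow, arXiv:2501.04152.
\bibitem{pw} J. Pan, L. Wang, Stability of electrokinetic Couette states in the Poisson-Nernst-Planck-Navier-Stokes system, arXiv:2609.29339.
\bibitem{rs} I. Rubinstein, L. Shtilman, Voltage against current curves of cation exchange membranes, J. Chem. Soc. Faraday Trans. 2, 75 (1979).
\bibitem{rz} I. Rubinstein, B. Zaltzman, Electro-osmotically induced convection at a permselective membrane, Phys. Rev. E 62 (2000).
\bibitem{rz2} I. Rubinstein, B. Zaltzman, Electro-osmotic slip of the second kind and instability in concentration polarization at electrodialysis membranes, Math. Models Methods Appl. Sci. 11 (2001).
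\bibitem{exp} S. M. Rubinstein et al., Direct observation of a nonequilibrium electro-osmotic instability, Phys. Rev. Lett. 101 (2008).
\bibitem{zr} B. Zaltzman, I. Rubinstein, Electro-osmotic slip and electroconvective instability, J. Fluid Mech. 579 (2007).
\end{thebibliography}
\end{document}
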